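\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}

\title{\bf Sub-Riemannian spheres at the end of an abnormal minimizer in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Martinet distribution is a field of planes on a 3-manifold which is contact outside a surface transversal to it. This surface is foliated by abnormal curves, whose short arcs are minimizing for every metric. Agrachev asked for the $C^1$-classification, for generic metrics, of the germs of the spheres at the points where they meet such a minimizer.

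We give this classification. There are exactly two germs, $z=-u_+^{5/2}|v|$ and $z=-u_+^2|v|-v_+^2|u|$, and every small sphere carries one of each. We also find all the minimizers ending near these points.
\end{abstract}

\section{Introduction}

A sub-Riemannian structure of rank 2 on a 3-dimensional manifold $M$ is given locally by two vector fields, declared orthonormal, whose iterated brackets span $TM$. Denote by $\Delta$ the field of planes that they generate.

Where one bracket is enough, $\Delta$ is contact, and the small spheres of generic metrics are well understood \cite{A96,EGK}. For a generic $\Delta$ the contact condition fails on a surface $\Zz$, which is transversal to $\Delta$ away from isolated points. The points of transversality are the Martinet points. The integral curves of the line field $\Delta\cap T\Zz$ are abnormal, and their short arcs are minimizing \cite{Mon,LS}. They are the basic example of abnormal minimizers.

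At the end of such a minimizer the distance is not Lipschitz, and the covectors of the nearby minimizers go to infinity. The theory of Lagrangian singularities therefore does not describe the sphere there. In Problem IV of \cite{Aopen}, Agrachev asked to \emph{classify the germs of the Martinet spheres at the points of optimal abnormal curves, for generic metrics, up to $C^1$ diffeomorphisms of $\R^3$}.

The closest earlier results concern the distribution $dz=\frac12y^2dx$ with the metrics
\begin{equation}\label{model}
(1+\alpha_1y)^2dx^2+(1+\alpha_2x+\alpha_3y)^2dy^2 .
\end{equation}
The flat case $\alpha_i=0$ was solved with elliptic functions in \cite{ABCK}. Bonnard and Tr\'elat \cite{BT} described the geodesics of \eqref{model} by a perturbed pendulum. They obtained the asymptotics of the section of the sphere by the plane $\{y=0\}$, with finer results in the integrable case $\alpha_2=0$. Tr\'elat studied the contact of the sphere with the abnormal direction \cite{T1}, and proved that the small spheres of \eqref{model} are not subanalytic if $\alpha_1\ne0$ \cite{T2}. More recently, the homeomorphism type and the Lipschitz regularity of small spheres were studied under an index condition \cite{RR}. To our knowledge the germ of the whole sphere had not been determined for any generic metric.

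In this paper we answer Agrachev's question. Write $u_+=\max(u,0)$. We prove that the generic germs are the germs at the origin of the two surfaces
\begin{align*}
\textbf{type I:}&\qquad z=-u_+^{5/2}\,|v|,\\
\textbf{type II:}&\qquad z=-u_+^{2}\,|v|-v_+^{2}\,|u| .
\end{align*}
In particular there are no moduli. The first surface has one edge ending at the origin, and the second has two. A small sphere centered at a Martinet point meets the abnormal curve through its center twice. For a generic metric one of these points is of type I and the other is of type II (Corollary \ref{c-small}). For the metrics \eqref{model}, ``generic'' means $\alpha_1\alpha_2(\alpha_1+\alpha_3)\neq0$. Theorem \ref{t-main} gives the same classification for any radius, as long as the abnormal arc is the only minimizer. We do not treat the Engel distribution in dimension 4, which \cite{Aopen} proposes as the next step.

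Two steps of our proof have counterparts in the work of Boscain, Charlot, Gaye and Mason on 3D almost-Riemannian structures \cite{BCGM}. They build coordinates from the geodesics leaving the singular surface. Then, in the nilpotent approximation, they fix the vertical component of the covector and project the corresponding curve of the wave front on the horizontal plane. The projections are ellipses, the sign of a Jacobian shows that they are nested, and the cut locus appears where the nesting stops.

We adapt their coordinates, and we study similar nested curves for the structure itself, letting the vertical component tend to infinity. The geodesics are no longer explicit, but the projected curves are asymptotic to circles, and we control them by geometric singular perturbation theory. The pendulum that appears in this limit is the one of \cite{ABCK,BT}. A minimizer close to the abnormal curve turns out to make at most one small loop, and the type of the germ depends on where this loop is placed.

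\medskip
{\bf Structure of the paper.} Section \ref{s-basic} recalls the definitions. Section \ref{s-local} gives the local representation and the statements. In Section \ref{s-min} we find the limit shape of the minimizers. In Section \ref{s-front} we construct the sheets of the wave front that contain them. In Section \ref{s-cut} we intersect these sheets and obtain the normal forms. Appendix \ref{a-gen} shows that our conditions are generic.

\section{Basic definitions}\label{s-basic}

Let $\Delta$ be a smooth bracket generating distribution of rank 2 on a 3-manifold $M$, with a smooth metric $g$. Let $d$ be the distance from a fixed point $q_0$, and let $\Sigma_r=\{d=r\}$. We assume that a closed ball of radius larger than $r$ is compact. This holds if $r$ is small, or if $M$ is complete.

\begin{definition}
The \emph{singular set} $\Zz$ is the set where $\Delta+[\Delta,\Delta]=\Delta$. A point of $\Zz$ is a \emph{Martinet point} if the brackets of length at most 3 span the tangent space there. Two germs of subsets of 3-manifolds are \emph{$C^1$-equivalent} if a germ of $C^1$ diffeomorphism maps one onto the other.
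\end{definition}

Near a Martinet point, $\Zz$ is a smooth surface transversal to $\Delta$. Sufficiently short integral arcs of $\Delta\cap T\Zz$ issuing from a Martinet point are the only minimizers between their endpoints \cite{LS}.

We use the following standard facts \cite{ABB}. A minimizer is normal or abnormal, and a nonconstant abnormal curve lies in $\Zz$. Normal extremals are the trajectories of the Hamiltonian $H=\frac12(\langle p,X_1\rangle^2+\langle p,X_2\rangle^2)$, where $X_1,X_2$ is an orthonormal frame. We always take $H=\frac12$. If $c:[0,r]\to M$ is normal with covector $p$, and $c^\mu$ is a differentiable variation of $c$ by horizontal curves starting from $c(0)$, then at $\mu=0$
\begin{equation}\label{first}
\partial_\mu\,\mathrm{length}(c^\mu)=\langle p(r),\partial_\mu c^\mu(r)\rangle .
\end{equation}

\section{Local representation and statement of the results}\label{s-local}

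Let $\gamma:[0,r]\to\Zz$ be an injective horizontal curve made of Martinet points and parameterized by arclength. Put $q_0=\gamma(0)$ and $q=\gamma(r)$. The following is the construction of \cite[Lemma 1]{BCGM}, carried out along $\gamma$.

\begin{lemma}\label{l-coord}
Near $\gamma$ there are coordinates $(x,y,z)$ such that $\gamma(t)=(t,0,0)$, $\Zz=\{y=0\}$, and
\[
X_1=\frac1G\,(\partial_x+P\,\partial_z),\qquad X_2=\partial_y
\]
is an orthonormal frame. Here $G=1$ on $\Zz$, and $P/y^2$ is smooth and positive.
\end{lemma}

\begin{proof}
Choose coordinates $(x,z)$ on $\Zz$ in which $\partial_x$ is a unit section of $\Delta\cap T\Zz$ and $\gamma(t)=(t,0)$. Let $y$ be the time along the normal extremals whose initial covector annihilates $T\Zz$. By transversality this defines coordinates near $\gamma$. The covector of these extremals is $dy$, so $\partial_y$ is the unit horizontal gradient of $y$. A horizontal field orthogonal to it annihilates $y$, which gives the form of $X_1$, with $G=1$ and $P=0$ on $\Zz$. The definition of a Martinet point gives $P_y=0$ and $P_{yy}\ne0$ on $\Zz$. Change the sign of $z$ if necessary.
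\end{proof}

Define functions of $x$ by
\[
G(x,y,0)=1+\kappa y+O(y^2),\qquad P(x,y,0)=\tfrac12ay^2+by^3+O(y^4),\qquad \chi=\kappa-\frac{2b}{a}.
\]
Other choices in Lemma \ref{l-coord} multiply $a$ by a positive constant, and may change the signs of $\kappa$ and $\chi$. We call {\bf (G)} the following set of conditions.
\begin{itemize}
\item[(G1)] $\kappa$ does not vanish identically on $[0,r]$.
\item[(G2)] $a$ attains its maximum over $[0,r]$ at a single point $x_*$. Moreover $a_x(x_*)\ne0$ if $x_*\in\{0,r\}$, and $a_{xx}(x_*)\neq0$ otherwise.
\item[(G3)] If $x_*<r$, then $\chi(x_*)\neq0$.
\end{itemize}

\begin{theorem}\label{t-main}
Assume that $\gamma$ is the only minimizer from $q_0$ to $q$, and that {\bf (G)} holds. Then the germ of $\Sigma_r$ at $q$ is $C^1$-equivalent
\begin{itemize}
\item to the germ of type I, if $x_*=r$;
\item to the germ of type II, if $x_*<r$.
\end{itemize}
The equivalence maps the ball to the region above the graph. The points of the edges other than $q$ are reached by exactly two minimizers. All other points of the germ are reached by exactly one.
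\end{theorem}

\begin{corollary}\label{c-small}
Let $q_0$ be a Martinet point of $\Delta$. The metrics with $\kappa(0)\,a_x(0)\,\chi(0)\ne0$ form an open and dense set. For each of them and every sufficiently small $r>0$, the sphere $\Sigma_r$ is of type I at the end of the abnormal minimizer along which $a$ increases. It is of type II at the end of the opposite one.
\end{corollary}

\begin{remark}
The two types are not equivalent. Indeed the set of points other than the origin near which the surface is not $C^1$ has one component for type I and two for type II. The exponents are invariants as well: at distance $\rho$ from the origin, the angle of an edge is comparable to $\rho^{5/2}$ for type I and to $\rho^2$ for type II.
\end{remark}

The proof also extends the result of \cite{T2} to generic analytic metrics.

\begin{corollary}\label{c-sub}
If the structure is analytic and $x_*=r$ in Theorem \ref{t-main}, then $\Sigma_r$ is not subanalytic at $q$. In particular this applies to the small spheres of the analytic metrics in Corollary \ref{c-small}.
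\end{corollary}

The hypotheses of Theorem \ref{t-main} are in force in Sections \ref{s-min}--\ref{s-cut}. We put
\[
\omega=\sqrt a,\qquad k=\frac{\omega(r)}{\omega(x_*)}\in(0,1],\qquad m=\frac{4a_x}{3\omega^3},\qquad K=\int_0^r\frac{\kappa^2}{a}\,dx>0 .
\]

\section{Minimizers close to the abnormal extremal}\label{s-min}

Along a normal extremal write $\langle p,X_1\rangle=\cos\theta$, $p_y=\sin\theta$, $p_z=-\lambda$ and $p_x=1+E$. Then $E=G\cos\theta+\lambda P-1$, and
\begin{equation}\label{ham}
\begin{gathered}
\dot x=\frac{\cos\theta}{G},\qquad \dot y=\sin\theta,\qquad \dot z=P\dot x,\qquad
\dot\theta=\frac{\lambda P_y+G_y\cos\theta}{G},\\
\dot\lambda=-(\lambda P_z+G_z\cos\theta)\,\dot x,\qquad \dot E=(\lambda P_x+G_x\cos\theta)\,\dot x .
\end{gathered}
\end{equation}
In particular (G1) says that $\gamma$ is not normal. Along an extremal we put $s=t-x$. Accordingly, near $q$ we use the coordinates $(s,y,z)$ with $s=r-x$.

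\subsection{The sphere is a graph}

\begin{lemma}\label{l-graph}
Near $q$, the sphere $\Sigma_r$ is the graph $z=\ph(s,y)$ of a continuous function, and the closed ball is $\{z\ge\ph\}$. Every minimizer ending on $\Sigma_r\setminus\{q\}$ near $q$ is normal, with $\lambda(r)>0$.
\end{lemma}

\begin{proof}
Parameterize the minimizers from $q_0$ on $[0,r]$ with constant speed. When their endpoints tend to $q$, they tend uniformly to $\gamma$, by compactness and uniqueness. Their speed tends to 1 and $\int\dot x\to r$, so $(\dot x,\dot y)\to(1,0)$ in $L^2$.

Choose $h\in C_c^\infty(0,r)$ with $\int\kappa h<0$. For such a minimizer $c=(x,y,z)$, let $c^\mu$ be the horizontal lift of $(x,y+\mu h)$ starting from $q_0$. Its length and its final height $z^\mu(r)$ converge in $C^1([0,\mu_0])$ to those of $\gamma^\mu$. If $\mu_0>0$ is small, the length of $\gamma^\mu$ has negative derivative on $[0,\mu_0]$, and the final height of $\gamma^{\mu_0}$ is positive.

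Hence there is a box around $q$ such that, for every minimizer $c$ ending in it, the length of $c^\mu$ has negative derivative and $c^{\mu_0}$ ends above the box. So $d$ is strictly decreasing in $z$ in the box. Since $d$ is continuous, the first assertion follows.

An abnormal minimizer of length $r$ close to $\gamma$ lies in $\{y=z=0\}$, so it is $\gamma$. For the other minimizers, \eqref{first} gives $\lambda(r)\,\partial_\mu z^\mu(r)>0$ at $\mu=0$. The monotonicity of $d$ excludes $\partial_\mu z^\mu(r)<0$. Thus $\lambda(r)>0$.
\end{proof}

From now on a \emph{sequence of minimizers} is a sequence of arclength minimizers from $q_0$ whose endpoints lie on $\Sigma_r\setminus\{q\}$ and tend to $q$. We omit its index and pass to subsequences freely.

\subsection{The pendulum approximation}

Along a sequence of minimizers we have $\dot\lambda=O(y^2)\lambda+O(y)$, so $\lambda(t)=(1+o(1))\lambda(0)+o(1)$. If $\lambda(0)$ were bounded, then $\gamma$ would be normal. Therefore $\lambda(0)\to+\infty$, by Lemma \ref{l-graph}. We set
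\[
\eps=\lambda(0)^{-1/2},\qquad \ell=\eps^2\lambda,\qquad \eta=y/\eps,\qquad S=s/\eps,\qquad \tau=t/\eps .
\]
A prime denotes the derivative with respect to the \emph{fast time} $\tau$. The equations become
\begin{equation}\label{fast}
\begin{gathered}
\eta'=\sin\theta,\qquad \theta'=\frac{\ell P_y/\eps+\eps G_y\cos\theta}{G},\qquad t'=\eps,\qquad s'=\eps\Big(1-\frac{\cos\theta}G\Big),\\
z'=\eps P\,\frac{\cos\theta}{G},\qquad \ell'=-\eps(\ell P_z+\eps^2G_z\cos\theta)\frac{\cos\theta}G ,
\end{gathered}
\end{equation}
where $P,G$ and their derivatives are evaluated at $(t-s,\eps\eta,z)$. The right-hand sides and $E$ are smooth up to $\eps=0$. The fast variables are $(\eta,\theta)$, and the slow ones are $w=(t,s,z,\ell)$. As long as $\eta$ is bounded, $z$ and $\ell-1$ are $O(\eps^2)$ for $t\in[0,r]$. Moreover
\begin{equation}\label{Eprime}
E'=\eps\,(\eta^2R_1+\eps\eta R_2)
\end{equation}
with smooth functions $R_1,R_2$.

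For $\eps=0$ and $(s,z,\ell)=(0,0,1)$ we have $R_1=\frac12a_x\cos\theta$, and \eqref{fast} is the pendulum
\[
\eta'=\sin\theta,\qquad\theta'=\omega^2\eta,\qquad E=\cos\theta-1+\tfrac12\omega^2\eta^2,\qquad \omega=\omega(t).
\]
The level $E=0$ consists of the saddles $\eta=0$, $\theta\in2\pi\mathbb Z$, and of the separatrices joining them. On the two separatrices leaving the origin,
\[
\theta=2\psi,\qquad \eta=\frac2\omega\sin\psi,\qquad \psi'=\omega\sin\psi,\qquad 0<|\psi|<\pi .
\]
Integrating from $\tau=-\infty$ to the point with angle $\psi$, we get
\begin{equation}\label{integrals}
\int(1-\cos\theta)\,d\tau=\frac2\omega(1-\cos\psi),\qquad
\int\tfrac12a\eta^2\cos\theta\,d\tau=\frac2\omega Z(\psi),
\end{equation}
where $Z(\psi)=\cos\psi-\frac23\cos^3\psi-\frac13$. A substitution shows that
\[
\frac2\omega Z(\psi)=a\,f\Big(\frac2\omega(1-\cos\psi),\frac2\omega\sin\psi\Big),\qquad
f(s,y)=\frac1{48}\Big(\frac{3y^4}{s}-6sy^2-s^3\Big).
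\]
We put $f(0,0)=0$. Over a whole separatrix on which $\eta$ has sign $\sigma$, the integrals \eqref{integrals} are $4/\omega$ and $af(4/\omega,0)$. Over the same separatrix we also have
\begin{equation}\label{whole}
\int R_1\eta^2\,d\tau=-m,\qquad \int\eta\cos^2\theta\,d\tau=\frac{\sigma\pi}{a},\qquad \int\eta^3\cos\theta\,d\tau=-\frac{2\sigma\pi}{a^2}.
\end{equation}

\begin{lemma}\label{l-energy}
Along a sequence of minimizers, $\eta$ is bounded and $\sup|E|\to0$.
\end{lemma}

\begin{proof}
We have $|\lambda P_x|\le C\lambda P=C(E+1-G\cos\theta)$, hence
\[
|\dot E|\le C\big(|E|+(1-\cos\theta)+|y|\big).
\]
Also $\int_0^r(1-\cos\theta)\,dt\to0$. By Gronwall's lemma, $\sup|E|\le C\inf|E|+o(1)$. Since $|E(0)|\le2$, both $E$ and $\lambda P$ are bounded, and so is $\eta$.

There is a fast interval of length 1 on which $\int(1-\cos\theta)\,d\tau\to0$. On it the solution converges to a solution of the pendulum with $\cos\theta\equiv1$, that is, to a saddle. Hence $\inf|E|\to0$.
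\end{proof}

Consider now any sequence of normal extremals from $q_0$ that tends to $\gamma$, with $\eps\to0$ and $\sup|E|\to0$. Since $\eta(0)=0$, we may take $\theta(0)\to0$. Every limit of its translates in fast time is a saddle or a separatrix.

A \emph{loop time} is a time at which $\theta\in\pi+2\pi\mathbb Z$. The \emph{sign} of the loop is the sign of $\eta$ at that time. The fast distance between two loop times tends to infinity. So does the fast distance from 0 to a loop time, because $\eta$ does not vanish on a separatrix.

Suppose that the number of loop times is bounded. A loop is \emph{complete} if its fast distance to the final time tends to infinity. Its \emph{position} is the limit of its time $t$. Seen from the final time, the sequence converges either to a saddle or to an arc of separatrix along which $\theta$ varies by $2\psi$, with $0<|\psi|<\pi$. We call $\psi$ the \emph{terminal angle}, and we put $\psi=0$ in the first case.

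\begin{lemma}\label{l-limit}
In this situation let $\mathcal T$ be the set formed by the loop times and the final time, measured in fast time. Then
\begin{equation}\label{tail}
|\eta|+|\sin\theta|\le C\big(\eps+e^{-c\,\mathrm{dist}(\tau,\mathcal T)}\big).
\end{equation}
Let $x_i$ be the positions of the complete loops. Put $s_i=4/\omega(x_i)$ and $(\hat s,\hat y)=\frac2{\omega(r)}(1-\cos\psi,\sin\psi)$. Then at $t=r$
\begin{equation}\label{limit}
S\to\hat s+\sum s_i,\qquad \eta\to\hat y,\qquad \frac z{\eps^3}\to a(r)f(\hat s,\hat y)+\sum a(x_i)f(s_i,0).
\end{equation}
\end{lemma}

\begin{proof}
A separatrix through a point with $\cos\theta\le\frac12$ reaches $\pi+2\pi\mathbb Z$ in bounded time, forward or backward. Hence $\cos\theta\ge\frac12$ at distance larger than some $T_0$ from $\mathcal T$. There $\eta''=Q\eta+O(\eps)$ with $Q\ge c^2>0$. Since $\eta(0)=0$, the maximum principle gives the bound on $\eta$. The bound on $\eta'=\sin\theta$ follows by interpolation, because $|\eta''|\le C(|\eta|+\eps)$ everywhere.

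At distance larger than $T\ge T_0$ from $\mathcal T$, the quantities $S'$, $z'/\eps^3$ and $E'/\eps$ are $O(\eta^2+\sin^2\theta+\eps^2)$. Their integrals over this set are therefore $O(\eps+e^{-2cT})$. On the remaining set we pass to the limit and use \eqref{integrals}. Then we let $T\to\infty$.
\end{proof}

\subsection{Number and position of the loops}

\begin{lemma}\label{l-upper}
Let $\eps_n\to0^+$ and $(s_n,y_n)/\eps_n\to(s,y)$ with $s>0$. For every $\rho\in(0,s]$,
\[
\limsup\frac{\ph(s_n,y_n)}{\eps_n^3}\le a(r)\,\Phi_{s,y}(\rho),\qquad \Phi_{s,y}(\rho):=f(\rho,y)+k^{-2}f(s-\rho,0).
\]
\end{lemma}

\begin{proof}
For a curve in the Euclidean $(\xi,\eta)$-plane, call \emph{excess} its length minus its displacement in $\xi$. Take $\xi'=\cos\theta$ along a separatrix with a suitable value of $\omega$. By \eqref{integrals} we obtain a curve, asymptotic to the $\xi$-axis in the past, with excess $\rho$, final height $y$, and $\int\frac12\eta^2d\xi=f(\rho,y)$. If $y=0$ we use the whole separatrix. If $\rho<s$, take a second such curve for the pair $(s-\rho,0)$.

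Decrease the two excesses slightly and cut off the tails, so that the arcs start on the axis and the second one ends on it. This changes the integrals as little as we wish. Dilate the arcs by $\eps_n$ and insert them in the $x$-axis. Place the second one near a point of $(0,r)$ close to $x_*$. Place the first one at the end, so that the curve ends at $(r-s_n,y_n)$ after a segment of length $o(\eps_n)$ parallel to the $y$-axis.

We have $G=1$ on the axis and $G=1+O(\eps_n)$ on the arcs. So the horizontal lift has length less than $r$ for large $n$. Its final height divided by $\eps_n^3$ is as close as we wish to $a(r)\Phi_{s,y}(\rho)$. Lemma \ref{l-graph} concludes the proof.
\end{proof}

Put $s_c=2\sqrt{k(1+k)}$. For $s>s_c|y|>0$, let $\rho_1$ be the smaller root of $s=(1+k)\rho+ky^2/\rho$, and put $f_1(s,y)=\Phi_{s,y}(\rho_1)$.

\begin{lemma}\label{l-split}
Let $y\ne0$. If $k=1$, the only minimum point of $\Phi_{s,y}$ on $(0,s]$ is $s$. If $k<1$, there is $\nu\in(0,1/s_c)$ such that the set of minimum points is
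\[
\{s\}\ \text{ if }|y|>\nu s,\qquad \{\rho_1,s\}\ \text{ if }|y|=\nu s,\qquad \{\rho_1\}\ \text{ if }|y|<\nu s .
\]
On the rays $|y|=\nu s$, the differential of $f_1-f$ is not zero.
\end{lemma}

\begin{proof}
By homogeneity and symmetry take $y=1$. Then
\[
16\,\partial_\rho\Phi=k^{-2}(s-\rho)^2-(\rho+1/\rho)^2,
\]
which has the sign of $s-(1+k)\rho-k/\rho$. For $s\le s_c$, the function $\Phi$ is strictly decreasing. For $s>s_c$, its local minimum points are $\rho_1$ and $s$.

The difference $\Theta(s)=f_1(s,1)-f(s,1)$ has a positive limit at $s_c$, and
\[
16\,\Theta_s=(s+1/s)^2-(\rho_1+1/\rho_1)^2 .
\]
This has the sign of $s\rho_1-1=(1+k)\rho_1^2+k-1$. If $k=1$, it is positive, so $\Theta>0$.

Let $k<1$. As $s$ grows, $\rho_1$ decreases strictly to 0. So $\Theta_s$ changes sign at most once, from $+$ to $-$. Moreover $\Theta\sim-(k^{-2}-1)s^3/48$ at infinity. Hence $\Theta$ has exactly one zero $1/\nu$, and this zero is simple.
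\end{proof}

\begin{proposition}\label{p-shape}
Along a sequence of minimizers the number of loop times is bounded, and one of the following holds. Here $(s,y)$ denotes the endpoint.
\begin{itemize}
\item[(i)] There is no complete loop. If $\psi\neq0$, then $|y|/s\to\cot(|\psi|/2)$. When $x_*<r$ this limit is at least $\nu$.
\item[(ii)] There is exactly one complete loop, and its position is $x_*$. If $x_*=r$, then $\psi=0$. If $x_*<r$, then $\lim|y|/s\le\nu$ and $\cos\psi>1/(1+2k)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $D=\int_0^r(1-\cos\theta)\,dt$. Since $y=O(\eps)$ along the curve, at the endpoint we have $s=D+O(\eps)$ and $z\ge-C\eps^2D$. If $D/\eps\to\infty$, then Lemma \ref{l-upper}, applied at the scale $D$, gives $z\le-cD^3$. This is a contradiction. So $D=O(\eps)$. Each loop contributes at least $c\eps$ to $D$, so their number is bounded.

Now compare \eqref{limit} with Lemma \ref{l-upper}, taking $\rho=\hat s$ if $\psi\ne0$ and $\rho\to0$ otherwise. If there is a complete loop, we get
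\[
\sum a(x_i)s_i^3\ge a(x_*)\Big(\sum s_i\Big)^3 .
\]
So there is only one, and its position is $x_*$.

If $\psi\neq0$, the same comparison shows that $\hat s$ is a minimum point of $\Phi$, and we apply Lemma \ref{l-split}. For the last inequality in (ii), note that $\hat s=\rho_1$ implies $\tan^2(\psi/2)=\hat s^2/\hat y^2<k/(1+k)$.
\end{proof}

\subsection{The sign of the loop}

The two signs of a loop give the same limit in \eqref{limit}. They are separated at the next order.

\begin{lemma}\label{l-reflect}
Consider a sequence of minimizers with endpoints over $(s,y)$ and with a complete loop of sign $\sigma$ at time $t_0$. If $x_*<r$, put $\bar y=y$. If $x_*=r$, assume that $r-t_0=O(\eps|\log\eps|)$, and put $\bar y=-y$. Then
\[
\ph(s,\bar y)\le\ph(s,y)-\Big(\frac{2\pi\sigma\chi(x_*)}{a(x_*)}+o(1)\Big)\eps^4 .
\]
In particular, if $x_*<r$, then $\sigma=-\operatorname{sign}\chi(x_*)$.
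\end{lemma}

\begin{proof}
Let $L=\log^2\eps$. Let $\vartheta(t)$ be continuous, equal to $-1$ for $|t-t_0|\le\eps L$, equal to 1 for $|t-t_0|\ge\eps(L+1)$, and affine in between. Let $(\bar\eta,\bar\theta)$ be the opposite of the limit separatrix at $t_0$. Choose $h\in C_c^\infty(\R)$ with $\int h'\sin\bar\theta=1$. Integrating by parts gives $\int a\bar\eta h\cos\bar\theta=-1$.

For bounded $\mu$, lift from $q_0$ the plane curve
\[
\Big(x(t),\ \vartheta(t)y(t)+\mu\eps^2h\big(\tfrac{t-t_0}{\eps}\big)\Big).
\]
It ends over $(s,\bar y)$. We compare its length and its height with those of the minimizer.

On the intervals where $\vartheta$ is not constant, \eqref{tail} gives $y=O(\eps^2)$ and $\dot y=O(\eps)$. These intervals change the length by $O(\eps^3)$ and the height by $O(\eps^5)$.

Where $\vartheta=-1$, the leading change of the speed is $\eps(-2\kappa\eta\cos^2\theta+\mu h'\sin\bar\theta)$. The leading change of $\dot z$ is $\eps^3(-2b\eta^3+\mu a\bar\eta h)\cos\theta$. We can pass to the limit in their integrals, by \eqref{tail} and because $\eps L\to0$.

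The height thus changes by $O(\eps^4)$ at all times. Since $G_z=O(\eps)$ and $P_z=O(\eps^2)$, the dependence of $G$ and $P$ on $z$ contributes only $O(\eps^5)$.

By \eqref{whole}, the length and the final height change respectively by
\[
\eps^2\Big(\mu-\frac{2\pi\sigma\kappa}{a}+o(1)\Big)\qquad\text{and}\qquad \eps^4\Big(\frac{4\pi\sigma b}{a^2}-\mu+o(1)\Big),
\]
with coefficients evaluated at $x_*$. Choose $\mu$ so that the length remains equal to $r$, and apply Lemma \ref{l-graph}.
\end{proof}

\section{Nested curves of the wave front}\label{s-front}

We now show that the extremals of Proposition \ref{p-shape} belong to a few two-parameter families. In each family we fix the vertical covector, that is $\eps$. The endpoints then describe a curve, whose projection on the $(s,y)$-plane we write as $\eps C_\eps$, with $C_\eps=(S,\eta)$. We prove that these projections are disjoint.

We say that maps $F_\eps(v)$, of class $C^1$ in $(\eps,v)$ for $\eps>0$, \emph{converge regularly} to $F_0$ if, uniformly,
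\[
F_\eps\to F_0,\qquad \partial_vF_\eps\to\partial_vF_0,\qquad \eps\partial_\eps F_\eps\to0 .
\]
A map that is $C^1$ up to $\eps=0$ has this property. The property is preserved by composition. It is also preserved by solving an equation near a nondegenerate solution of the limit equation.

\subsection{Passing near the saddle}

We use Fenichel's normal form \cite{Fen,Jones} together with Deng's lemma \cite{Deng,Sch}, in the following form.

\begin{theorem}[Fenichel, Deng, Schecter]\label{t-fen}
Consider a smooth system $\zeta'=Y(\zeta,w,\eps)$, $w'=\eps W(\zeta,w,\eps)$, with $\zeta\in\R^2$ and $w$ near a compact box $\mathcal B$. Assume that $\zeta=0$ is a hyperbolic saddle of $Y(\cdot,w,0)$ for every $w$. Fix an integer $n$.

For small $\eps$ there are coordinates $(\xi_1,\xi_2,\tilde w)$ on a neighborhood $\{|\xi_1|,|\xi_2|\le\delta\}$ of $\{0\}\times\mathcal B$, of class $C^n$ jointly with $\eps$ and with $\tilde w=w$ for $\eps=0$, in which
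\[
\xi_1'=-A_1\xi_1,\qquad \xi_2'=A_2\xi_2,\qquad \tilde w'=\eps\big(W_0(\tilde w,\eps)+\xi_1\xi_2W_1\big).
\]
Here the functions $A_1,A_2$ are bounded below by a positive constant.

Let $T\ge1$ with $\eps T$ bounded, and let $\bar w$ be a solution of $\bar w'=\eps W_0(\bar w,\eps)$ that stays in $\mathcal B$ on $[0,T]$. Then this neighborhood contains exactly one solution with prescribed $\xi_1(0),\xi_2(T)\in[-\delta,\delta]$ and $\tilde w(0)=\bar w(0)$. The quantities $\xi_2(0)$, $\xi_1(T)$ and $\tilde w(T)-\bar w(T)$ are $O(e^{-cT})$ for some $c>0$. The same holds for their derivatives of order at most $n$ with respect to the prescribed values, $\eps$ and $T$.
\end{theorem}

For \eqref{fast}, invariance shows that the slow manifold $\{\xi_1=\xi_2=0\}$ satisfies
\begin{equation}\label{slow}
\eta=-\eps\kappa/a+O(\eps^2),\qquad\theta=O(\eps^2),\qquad\text{when }(s,z,\ell-1)=O(\eps).
\end{equation}

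\begin{lemma}\label{l-pass}
Fix $0<\theta_1<\theta_2<2\pi$ and $\delta>0$. There is $\delta_1>0$ such that the following holds for all sufficiently small $\eps$. Prescribe
\begin{itemize}
\item times $t^\In,t^\Out\in[-\delta_1,r+\delta_1]$ with $t^\Out-t^\In\ge\delta$;
\item angles $\theta^\In=2\psi^\In$ and $\theta^\Out=2\psi^\Out$ in $[-\theta_1,\theta_1]$;
\item values $(s^\In,z^\In,\ell^\In)$ within $\delta_1$ of $(0,0,1)$.
\end{itemize}
Then \eqref{fast} has exactly one solution with these boundary values along which $|E|\le\delta_1$ and $|\theta|\le\theta_2$. We call it a \emph{passage}. Along it $E=O(\eps)$.

The other boundary values, as well as $(s^\Out-s^\In)/\eps$, $E^\In/\eps$ and $E^\Out/\eps$, are $C^3$ functions of the data and of $\eps$, up to $\eps=0$. For $\eps=0$ and $(s^\In,z^\In,\ell^\In)=(0,0,1)$ they satisfy
\begin{gather*}
\eta^\In=-\Big[\frac{2\sin\psi}\omega\Big]^\In,\quad \eta^\Out=\Big[\frac{2\sin\psi}\omega\Big]^\Out,\quad
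\frac{E^\In}\eps=-\tfrac32\big[mZ(\psi)\big]^\In,\quad \frac{E^\Out}\eps=\tfrac32\big[mZ(\psi)\big]^\Out,\\
\frac{s^\Out-s^\In}{\eps}=\Big[\frac2\omega(1-\cos\psi)\Big]^\In+\Big[\frac2\omega(1-\cos\psi)\Big]^\Out .
\end{gather*}
\end{lemma}

\begin{proof}
Take a point with $|\theta|\le\theta_2$ and small $E$, outside a given neighborhood of the saddle. It is close to a separatrix, so its orbit leaves $\{|\theta|\le\theta_2\}$ in bounded fast time, forward or backward. Hence a solution as in the statement lies in the neighborhood of Theorem \ref{t-fen}, once a fixed fast time $T_0$ is removed at each end.

Apply that theorem with large $n$ and $T=(t^\Out-t^\In)/\eps-2T_0$. The remainders and their derivatives are $O(e^{-c/\eps})$. The point $\bar w(T)$ is given by the flow of $W_0(\cdot,\eps)$ for the time $\eps T$. So the two ends of the solution are $C^4$ in the parameters up to $\eps=0$. This remains true after prolonging the solution by $T_0$ on both sides.

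For $\eps=0$, the two ends run along the stable and the unstable curve of the saddle, and $\theta$ is a coordinate on each of these curves. By the inverse function theorem we can replace the parameters $\xi_1(0),\xi_2(T),\tilde w(0)$ by $\theta^\In,\theta^\Out,w^\In$. This proves existence and uniqueness. It also proves the smoothness assertion, since $s^\Out-s^\In$, $E^\In$ and $E^\Out$ vanish for $\eps=0$.

The distance to the slow manifold decays exponentially from both ends, and $E=O(\eps^2)$ in the middle. Integrating $s'$ and \eqref{Eprime} as in Lemma \ref{l-limit} gives $E=O(\eps)$ and the stated values.
\end{proof}

For a passage starting at $q_0$ we have $w^\In=(0,0,0,1)$ and $\eta^\In=0$. The last equation determines $\theta^\In=O(\eps)$ as a $C^3$ function of $(\theta^\Out,t^\Out,\eps)$. We call these solutions \emph{initial passages}.

We also need the solutions that come near the saddle with negative energy of order $\eps$. They cross the line $\eta=0$ and leave after a fast time of order $|\log\eps|$.

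\begin{lemma}\label{l-cross}
Given $e_*>0$, there is $\eta_0>0$ such that the following holds for small $\eps$. Put $e=-E/\eps$. Consider a solution with initial values satisfying $|\eta|\le\eta_0$, $\cos\theta>0$ and $e\in[e_*/2,2e_*]$, with $S$ bounded and $(z,\ell)$ near $(0,1)$. As long as $|\eta|\le\eta_0$,
\begin{equation}\label{sin}
\sin^2\theta=\eps U+\eta^2V,
\end{equation}
where $U,V$ are smooth functions of $(\eta,e,t,S,z,\ell,\eps)$, bounded above and below by positive constants. For $\eps=\eta=z=0$ and $\ell=1$ we have $U=2e$ and $V=a(t)$.

In particular $\eta$ is monotone. The values of $(e,t,S,z,\ell)$, as functions of $\eta$ and of the initial values, converge regularly, and they differ from their limits by $O(\eps|\log\eps|)$. In the limit, $t,z,\ell$ are constant. The increments of $e$ and $S$ are the integrals of $-R_1\eta^2$ and $1-\cos\theta$ along the corresponding arcs of separatrices.
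\end{lemma}

\begin{proof}
Write $G=1+y\tilde G$ and $P=y^2\tilde P$. The definition of $E$ gives
\[
G\,(1-\cos\theta)=\eps(e+\eta\tilde G)+\eta^2\ell\tilde P .
\]
This yields \eqref{sin} as long as $e\in[e_*/4,4e_*]$, if $\eta_0$ is small.

By \eqref{fast} and \eqref{Eprime}, the fast derivative of $(e,t,S,z,\ell)$ has the form $\eps A+\eta^2B$, with $A,B$ smooth in the same variables as $U,V$. Taking $\eta$ as the independent variable, we obtain a system with right-hand side
\[
F_\eps=\pm\frac{\eps A+\eta^2B}{\sqrt{\eps U+\eta^2V}},\qquad F_0=\pm|\eta|\,\frac{B}{\sqrt V}\Big|_{\eps=0}.
\]
Since $F_\eps=O(\sqrt\eps+|\eta|)$, the variable $e$ does stay in $[e_*/4,4e_*]$.

The difference $F_\eps-F_0$, its first derivatives in the unknowns, and $\eps\partial_\eps F_\eps$ are all $O(\eps/\sqrt{\eps+\eta^2})$. This bound is $O(\sqrt\eps)$ uniformly, and its integral in $\eta$ is $O(\eps|\log\eps|)$. Apply Gronwall's lemma to the system and to its variational equations.
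\end{proof}

\subsection{Extremals without a complete loop}

We begin with a criterion for nesting.

\begin{lemma}\label{l-cone}
Let $C_\eps=(S_\eps,\eta_\eps)$ converge regularly near a compact interval $I$. Assume that in the limit $S>0$ and the slope $\eta/S$ has nonzero derivative. Then $(\eps,v)\mapsto\eps C_\eps(v)$ is a $C^1$ embedding for small $\eps$ and $v\in I$. For every compact set of slopes interior to the limit range, its image contains all points $(s,y)$ with $s>0$ small and $y/s$ in that set.
\end{lemma}

\begin{proof}
Fixing the slope determines $v$ as a function of $\eps$, with $\eps\partial_\eps v\to0$. Along this curve $d\log s/d\log\eps\to1$.
\end{proof}

Fix $\theta_1<2\pi$. Let $\F_0$ be the family of initial passages with $t^\Out=r$ and final angle $|\theta|<\theta_1$. A sequence of minimizers in case (i) of Proposition \ref{p-shape} satisfies $|\theta|\le\max(\pi,2|\psi|)+o(1)$ at all times. So it eventually belongs to $\F_0$, provided $2|\psi|<\theta_1$.

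For this family $C_\eps(\theta)$ is $C^3$ up to $\eps=0$, and
\[
C_0(\theta)=\frac2{\omega(r)}\Big(1-\cos\frac\theta2,\ \sin\frac\theta2\Big).
\]
The circles $\eps C_0$ are all tangent at the origin. Condition (G1) separates the true curves there.

\begin{proposition}\label{p-zero}
For small $\eps$, the map $(\eps,\theta)\mapsto(s,y)=\eps C_\eps(\theta)$ is a $C^1$ embedding. Moreover
\begin{equation}\label{flat}
s_+\le C|\theta|\,|y|\qquad\text{for small }\theta\text{ and }\eps .
\end{equation}
\end{proposition}

\begin{proof}
Write $\omega=\omega(r)$. When the final angle is 0, both ends of the passage are within $O(\eps)$ of the slow manifold. By \eqref{slow},
\[
\dot s=1-\frac{\cos\theta}{G}=-\eps^2\frac{\kappa^2}a+O(\eps^3)+O(\eps^2)\big(e^{-ct/\eps}+e^{-c(r-t)/\eps}\big).
\]
Hence $C_\eps(0)=(-K\eps+O(\eps^2),\,O(\eps))$.

The Jacobian of the map is $\eps J$, where $J=(S+\eps S_\eps)\eta_\theta-(\eta+\eps\eta_\eps)S_\theta$ and subscripts now denote derivatives. We have
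\[
J(\theta,0)=-\frac2{\omega^2}\Big(1-\cos\frac\theta2\Big),\qquad J(0,\eps)=-\frac{2K}\omega\,\eps+O(\eps^2).
\]
Since $J$ is $C^2$,
\[
J(\theta,\eps)=J(\theta,0)+J(0,\eps)+O(\eps|\theta|)\le-c(\theta^2+\eps).
\]
So the map is a local diffeomorphism.

In the same way, $S\le C\theta^2-K\eps/2$ for small $\theta$ and $\eps$. If $S>0$, then $\eps=O(\theta^2)$, and hence $|\eta|\ge c|\theta|$. This proves \eqref{flat}.

For small $|\theta|$, say $|\theta|\le\theta_0$, the coordinate $y$ is increasing in $\theta$. The values of $\eps$ for which a given $y$ is attained form an interval, since $|y|$ increases with $\eps$ at $\theta=\pm\theta_0$. On this interval $ds/d\eps=J/\eta_\theta<0$. So the map is injective for $|\theta|\le\theta_0$.

Finally, suppose that there are pairs of distinct parameters with the same image and with both values of $\eps$ tending to 0. The two limit angles are not both zero, by the previous paragraph. By \eqref{flat}, it is impossible that exactly one is zero. If neither is zero, they are equal, because the limit slope is $\cot(\theta/4)$. This contradicts Lemma \ref{l-cone}.
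\end{proof}

\subsection{Extremals with a loop}

\begin{proposition}\label{p-loop}
For each sign $\sigma$ there is a family $\F_\sigma$ of extremals of length $r$ from $q_0$, along which $E=O(\eps)$, with the following properties.
\begin{itemize}
\item[(a)] Let $x_*<r$, and let $I$ be a compact interval around 0 on which $\cos\psi>1/(1+2k)$. The family is parameterized by small $\eps$ and by $\psi\in I$, with $\theta(r)=2\pi\sigma+2\psi$. As $\eps\to0$ it has one complete loop, of sign $\sigma$ and position $x_*$, and regularly
\[
C_\eps\to\frac2{\omega(r)}\,(1+2k-\cos\psi,\ \sin\psi).
\]
A sequence of minimizers with a complete loop of sign $\sigma$ and terminal angle interior to $I$ eventually belongs to $\F_\sigma$.

\item[(b)] Let $x_*=r$. The family is parameterized by small $\eps$ and by the final value $\eta\in[-\eta_1,\eta_1]$, for some $\eta_1>0$. At the endpoint
\[
S=\frac2{\omega(r)}\Big(1+\sqrt{1-a(r)\eta^2/4}\Big)+O(\eps|\log\eps|),\qquad \sin\theta=-\sigma\sqrt{\eps U+\eta^2V},
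\]
and $S$ converges regularly. The functions $U,V$ are bounded above and below by positive constants, and they tend to $2m(r)$ and $a(r)$ as $(\eps,\eta)\to0$. There is one loop time $t_0$. It has sign $\sigma$, and $r-t_0=O(\eps|\log\eps|)$.

A sequence of minimizers eventually belongs to $\F_+\cup\F_-$ if it has a complete loop. The same holds if it has none and $\pi-|\psi|$ is smaller than a fixed positive constant.
\end{itemize}
\end{proposition}

\begin{proof}
We take $\sigma=+$, the other sign being identical. We glue two arcs at a point where $\eta$ is positive and bounded away from 0. At such a point, for given $\theta$ and $w$, the values of $\eta$ agree if and only if those of $E$ agree. Since \eqref{fast} is periodic in $\theta$, Lemma \ref{l-pass} also applies to $\theta-2\pi$.

\smallskip
\emph{Case $0<x_*<r$.} Take the initial passage ending at time $t_0$ with $\theta=\pi$. From its final slow variables, take the passage near the saddle $2\pi$ that starts with $\theta=\pi$ and ends at time $r$ with $\theta=2\pi+2\psi$.

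The difference of the two values of $E/\eps$ at $t_0$ is $C^1$ up to $\eps=0$. Since $Z(\pm\pi/2)=-\frac13$, it equals $-m(t_0)$ for $\eps=0$. By (G2), $x_*$ is a simple zero of $m$. So the gluing equation has a unique solution $t_0(\eps,\psi)$ near $x_*$, which is $C^1$ up to $\eps=0$. Lemma \ref{l-pass} gives the limit of $C_\eps$.

A minimizer as in (a), cut at the time of its complete loop, consists of two such passages. Hence it belongs to the family.

\smallskip
\emph{Case $x_*=0$.} Here $e_*=-m(0)$ is positive. Start from $q_0$ with $\theta>0$ small and $E=-\eps e_0$, where $e_0$ is close to $e_*$. Follow the solution until $\eta=\eta_0$, using Lemma \ref{l-cross}. From the values of $\theta$ and $w$ so obtained, take the passage near the saddle $2\pi$ that ends at time $r$ with $\theta=2\pi+2\psi$.

The two limit arcs make up a whole separatrix. So, by \eqref{whole}, the difference of the two values of $E/\eps$ converges regularly to $-e_0-m(0)$. The gluing equation therefore has a unique solution $e_0(\eps,\psi)$ near $e_*$, and it converges regularly. The two lemmas give the limit of $C_\eps$.

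For a sequence of minimizers as in (a), \eqref{tail} gives $E=O(\eps^2)$ at $t=r/2$. Integrating \eqref{Eprime} over $0\le t\le r/2$ as in Lemma \ref{l-limit}, we get $-E(0)/\eps\to e_*$. So Lemma \ref{l-cross} applies to its initial arc, which leads to the complete loop. The rest of the minimizer is a passage. Hence it belongs to the family.

\smallskip
\emph{Case $x_*=r$.} Here $e_*=m(r)$ is positive. Choose $\theta_0<2\pi$ so close to $2\pi$ that
\[
2\eta_1:=\frac2{\omega(r)}\sin\frac{\theta_0}2<\eta_0\qquad\text{and}\qquad -\tfrac32Z(\theta_0/2)\in\big(\tfrac12,2\big).
\]
Take the initial passage ending with $\theta=\theta_0$ at a time $t_1$ close to $r$. Lemma \ref{l-cross} applies to its continuation, with $\sin\theta<0$. Follow it until $\eta$ takes a given value in $[-\eta_1,\eta_1]$.

The final time is $t_1+O(\eps|\log\eps|)$, and it converges regularly to $t_1$. So it equals $r$ for a unique $t_1=r+O(\eps|\log\eps|)$, which converges regularly. The formulas in (b) now follow from Lemmas \ref{l-pass} and \ref{l-cross}.

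A sequence of minimizers as in (b) first reaches $|\theta|=\theta_0$ at a time $t_1\to r$, and it is an initial passage until then. Afterwards it stays in the region $|\eta|<\eta_0$. Otherwise, by Lemma \ref{l-cross}, it would cross $\eta=0$ and follow a second separatrix. This would give two complete loops, or a complete loop and $\psi\ne0$, against Proposition \ref{p-shape}. Its final value of $\eta$ lies in $(-\eta_1,\eta_1)$ if the constant in (b) is small. Hence it belongs to $\F_+\cup\F_-$.
\end{proof}

Lemma \ref{l-cone} applies to these families. In (a), the derivative of the limit slope has the sign of $(1+2k)\cos\psi-1$, and the slopes exhaust $(-1/s_c,1/s_c)$ as $I$ grows. In (b), the limit slope has positive derivative.

Thus the endpoints of $\F_j$, for $j\in\{0,+,-\}$, form the graph of a $C^1$ function $\ph^j$. By \eqref{first}, the final covector annihilates the tangent plane of this graph. Hence
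\begin{equation}\label{grad}
\partial_s\ph^j=-\frac{\eps^2(1+E)}{\ell},\qquad \partial_y\ph^j=\frac{\eps^2\sin\theta}{\ell},
\end{equation}
with $E=O(\eps)$ and $\ell=1+O(\eps^2)$ evaluated at $t=r$. By Lemma \ref{l-graph} we have $\ph\le\ph^j$. Equality holds exactly when the corresponding member of $\F_j$ is a minimizer.

\section{Cut locus and normal forms}\label{s-cut}

In this section we prove Theorem \ref{t-main}. All statements concern a sufficiently small neighborhood of the origin of the $(s,y)$-plane. A property that holds eventually along a subsequence of every sequence of minimizers holds for all minimizers ending in such a neighborhood.

\subsection{Case $x_*<r$}

Let $\sigma=-\operatorname{sign}\chi(x_*)$. Choose $\theta_1$ with $\cot(\theta_1/4)<\nu$. Choose $I$ so that the range of the limit slopes of $\F_\sigma$ contains $[-\nu,\nu]$ in its interior.

By Propositions \ref{p-shape} and \ref{p-loop} and Lemma \ref{l-reflect}, every minimizer other than $\gamma$ belongs to $\F_0$ or to $\F_\sigma$. Fix a small $\delta>0$. The first case occurs only where $|y|\ge(\nu-\delta)s$; for $\psi=0$ this follows from \eqref{flat}. The second case occurs only where $|y|\le(\nu+\delta)s$. Therefore
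\[
\ph=\ph^0\ \text{ on }\{|y|>(\nu+\delta)s\},\qquad \ph=\ph^\sigma\ \text{ on }\{|y|<(\nu-\delta)s\},
\]
and $\ph=\min(\ph^0,\ph^\sigma)$ on the two cones $\big||y|/s-\nu\big|<2\delta$.

On these cones \eqref{limit} gives
\[
\ph^\sigma-\ph^0=a(r)(f_1-f)+o(s^3).
\]
By \eqref{grad}, the differentials divided by $s^2$ converge uniformly as functions of the slope. So this relation can be differentiated, with an error $o(s^2)$.

By Lemma \ref{l-split} and the implicit function theorem, $\ph^\sigma=\ph^0$ exactly on two $C^1$ curves $y=y_\pm(s)$, with $y_\pm/s\to\pm\nu$. Along each of them, $s^{-2}d(\ph^\sigma-\ph^0)$ tends to a nonzero covector. This covector annihilates $(1,\pm\nu)$, so $dy_\pm/ds\to\pm\nu$.

Thus there are two edges. They are $C^1$ up to the origin, with independent tangents, and the jump of $d\ph$ across each of them is asymptotic to $s^2$ times a nonzero covector.

\subsection{Case $x_*=r$}

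Here $a,a_x,\omega,\chi$ are evaluated at $r$. Fix a small $\delta>0$, and choose $\theta_1$ with $\cot(\theta_1/4)<\delta/2$. By Proposition \ref{p-shape}, the minimizers over $\{|y|>\delta s/2\}$ belong to $\F_0$. By \eqref{flat} and Proposition \ref{p-loop}, those over the cone $\{s>0,\ |y|\le\delta s\}$ belong to $\F_+\cup\F_-$. On this cone we thus have $\ph=\min(\ph^+,\ph^-)$, and by \eqref{grad}
\begin{equation}\label{mono}
\partial_y\ph^+\le-cs^{5/2},\qquad\partial_y\ph^-\ge cs^{5/2}.
\end{equation}

A sequence in $\F_\sigma$ with $\lim\sigma y/s<0$ has both a complete loop and a nonzero terminal angle. By Proposition \ref{p-shape} it is not a sequence of minimizers. Together with \eqref{mono}, this shows that $\ph^+=\ph^-$ on a single curve $y=y_c(s)$, of class $C^1$ for $s>0$, and that $y_c=o(s)$. We have $\ph=\ph^+$ for $y\ge y_c$ and $\ph=\ph^-$ for $y\le y_c$.

Let $y=vs^{3/2}$ with $v$ bounded. Proposition \ref{p-loop} gives $\eps=\frac14\omega s\,(1+O(s|\log s|))$ in both families. By \eqref{grad},
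\begin{equation}\label{fine}
\partial_s\ph^\pm=-\frac{as^2}{16}+O(s^3|\log s|),\qquad \partial_y\ph^\pm=\mp s^{5/2}\big(N(v)+o(1)\big),
\end{equation}
where
\[
N(v)=\frac a{16}\sqrt{16v^2+\frac{2a_x}{3a}} .
\]

Over $(s,|y_c|)$ the member of $\F_+$ is a minimizer, and over $(s,-|y_c|)$ the member of $\F_-$ is a minimizer. Both have a complete loop, since $y_c=o(s)$, and for both $\eps\sim\omega s/4$. Applying Lemma \ref{l-reflect} to each of them gives two opposite inequalities, whence
\[
\int_{-y_c}^{y_c}|\partial_y\ph|\,dy=\ph(s,|y_c|)-\ph(s,-|y_c|)=\Big(\frac{\pi a\chi}{128}+o(1)\Big)s^4 .
\]
The integral here is oriented. By \eqref{mono} we get $y_c=O(s^{3/2})$. Then \eqref{fine} shows that $y_c/s^{3/2}$ tends to the unique $v_*$ such that
\[
2\int_0^{v_*}N(v)\,dv=\frac{\pi a\chi}{128}.
\]
By \eqref{fine} again, $s^{-5/2}d(\ph^+-\ph^-)\to-2N(v_*)\,dy$ along the curve, and so $dy_c/ds\to0$.

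Thus there is one edge. It is $C^1$ up to the origin, and the jump of $d\ph$ across it is asymptotic to $s^{5/2}$ times a nonzero covector.

\subsection{End of the proof of Theorem \ref{t-main}}

Each family has at most one member over a given point, so the assertion on the number of minimizers is proved. By \eqref{grad}, $d\ph\to0$ at the origin. It remains to construct the diffeomorphism. Let $\alpha=5/2$ if there is one edge, and $\alpha=2$ if there are two.

Let $c_1,c_2$ be the projections of the edges, parameterized by $s$ and extended linearly to negative parameters. If there is only one edge, put $c_2(v)=(0,v)$. Use $(u,v)\mapsto c_1(u)+c_2(v)$ as a $C^1$ chart of the plane.

Near an edge, $\ph$ is the minimum of two $C^1$ functions. So the jump of $\partial_v\ph$ across $\{v=0,\,u>0\}$ has the form $-2A_1u^\alpha h_1(u)$, with $A_1>0$ and $h_1$ continuous, $h_1(0)=1$. Define $A_2,h_2$ in the same way for the second edge. If there is none, put $A_2=0$ and $h_2=1$. Extend $h_1,h_2$ by 1 to negative arguments, and set
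\[
\tilde u=u+\int_0^u\big(h_2(v+t)-h_2(t)\big)dt,\qquad \tilde v=v+\int_0^v\big(h_1(u+t)-h_1(t)\big)dt .
\]
These functions are $C^1$, as one sees by writing them with primitives of $h_1,h_2$. The map $(u,v)\mapsto(\tilde u,\tilde v)$ is the identity on both axes, so it is a local diffeomorphism. Moreover $\partial_v\tilde v(u,0)=h_1(u)$ and $\partial_u\tilde u(0,v)=h_2(v)$.

It follows that the differential of
\[
R=\ph+A_1\tilde u_+^\alpha|\tilde v|+A_2\tilde v_+^\alpha|\tilde u|
\]
has no jump across the edges. It tends to 0 at the origin, so $R$ is $C^1$. Hence
\[
(u,v,z)\mapsto(\tilde u,\ \tilde v,\ z-R(u,v))
\]
is a germ of $C^1$ diffeomorphism. It maps the sphere onto the graph of $-A_1\tilde u_+^\alpha|\tilde v|-A_2\tilde v_+^\alpha|\tilde u|$, and the ball onto the region above it. A rescaling of $\tilde u$ and $\tilde v$ makes the nonzero coefficients equal to 1. \qed

\subsection{Proof of Corollary \ref{c-sub}}

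The coordinates of Lemma \ref{l-coord} can be taken analytic. Suppose that $\Sigma_r$ is subanalytic at $q$. Then the restriction of $\ph$ to a small compact box is definable in the o-minimal structure $\R_{\mathrm{an}}$. Fix $v_0>v_*$. By \eqref{fine}, for every $v>v_0$,
\[
\lim_{s\to0^+}\frac{\ph(s,v_0s^{3/2})-\ph(s,vs^{3/2})}{s^4}=\int_{v_0}^vN .
\]
The left-hand side is definable in $v$. The right-hand side is an algebraic function plus a nonzero multiple of $\operatorname{arcsinh}(cv)$, with $c>0$. So $\sinh$ would be definable on a half-line. This is impossible, because functions of one variable definable in $\R_{\mathrm{an}}$ grow at most polynomially \cite{vdD}. \qed

\appendix
\section{Genericity of (G1), (G2), (G3)}\label{a-gen}

The distribution and the point $q_0$ are fixed. The coordinates of Lemma \ref{l-coord} are obtained by solving ordinary differential equations. So $\kappa,a,\chi$ depend continuously on the metric in the $C^\infty$ topology, and our conditions are open.

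To prove density, replace the metric $G^2dx^2+dy^2$ near $\gamma$ by
\[
(G+\mu_1y)^2dx^2+(h(x)+\mu_2y)^2dy^2,
\]
where $\mu_1,\mu_2$ are small constants and the function $h$ is close to 1. This does not change the arclength along $\gamma$. The geodesics used in Lemma \ref{l-coord} still leave $\Zz$ in the direction $\partial_y$, so $\dot x=O(t)$ and $\dot z=P\dot x=O(t^3)$ along them. Hence the new coordinates are
\[
\tilde x=x+O(y^2),\qquad\tilde y=hy+\tfrac12\mu_2y^2+O(y^3),\qquad\tilde z=z+O(y^4).
\]
Substituting in the metric and in the form $dz-P\,dx$, we find
\begin{equation}\label{pert}
\tilde a=\frac a{h^2},\qquad\tilde\kappa=\frac{\kappa+\mu_1}h,\qquad\tilde\chi=\frac{\chi+\mu_1}h+\frac{\mu_2}{h^2}.
\end{equation}
We can therefore obtain (G2) by choosing $h$, then (G1) by choosing $\mu_1$, and then (G3) by choosing $\mu_2$. In the same way we obtain $\kappa(0)a_x(0)\chi(0)\ne0$.

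Applied to the flat metric, \eqref{pert} shows that the metrics \eqref{model} have $\kappa(0)=\alpha_1$, $a_x(0)=-2\alpha_2$ and $\chi(0)=\alpha_1+\alpha_3$.

\medskip
\noindent{\bf Proof of Corollary \ref{c-small}.} Openness and density have just been proved. For small $r$, the two abnormal arcs of length $r$ issuing from $q_0$ are the only minimizers between their endpoints \cite{LS}. On both, $\kappa$, $a_x$ and $\chi$ do not vanish. Passing from one arc to the other amounts to the change $(x,z)\mapsto(-x,-z)$, which reverses the sign of $a_x$. So {\bf (G)} holds for both arcs, with $x_*=r$ for one of them and $x_*=0$ for the other. Apply Theorem \ref{t-main}. \qed

\end{document}
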